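\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sh}{\mathcal{S}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title{The Rabinowitz minimal periodic solution conjecture on convex Hamiltonian systems: the sharp dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the dimensions in which the Rabinowitz minimal period conjecture holds for convex $C^2$ Hamiltonians on $\R^{2n}$ whose Hessian may degenerate. It holds for $n\le 2$. It fails for every $n\ge3$, even for smooth reversible Hamiltonians whose Hessian is positive definite outside a compact subset of a subspace of codimension two. For $n\ge2$ we show that some $T$-periodic solution has minimal period at least $T/(n-1)$. If the Ambrosetti--Rabinowitz inequality holds everywhere with exponent greater than $1+\sqrt2$, the conjecture is true for convex $C^2$ Hamiltonians in all dimensions.
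\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

\subsection{Minimal periodic solution problem for convex Hamiltonian systems}

We study the autonomous system
\begin{equation}\label{e:HS}
\dot x=JH'(x),\qquad x=(p,q)\in\R^{2n},\qquad J=\begin{pmatrix}0&-I_n\\ I_n&0\end{pmatrix},
\end{equation}
under the hypotheses of Rabinowitz:
\begin{enumerate}
\item[(H1)] $H\ge0$;
\item[(H2)] $H(x)=o(|x|^2)$ as $x\to0$;
\item[(H3)] for some $\mu>2$ and $\bar r>0$, we have $0<\mu H(x)\le x\cdot H'(x)$ whenever $|x|\ge\bar r$.
\end{enumerate}
In \cite{Ra78} he found a non-constant $T$-periodic solution for each $T>0$. He conjectured that there is also a solution whose \emph{minimal} period is $T$.

After work of Ambrosetti and Mancini \cite{AM81}, Ekeland and Hofer \cite{EH85} proved the conjecture for $H\in C^2$ with $H''(x)$ positive definite for $x\ne0$. Later work aimed at removing the strictness. Dong and Long \cite{DL97} needed only that, along the variational solution, $H''$ be semi-positive definite with positive definite time integral. For a general convex $H\in C^2$, Fei, Kim and Wang \cite{FKW99} obtained a $T$-periodic solution of minimal period at least $T/(2n)$.

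There is a parallel theory for reversible systems, that is, under the condition
\begin{enumerate}
\item[(H4)] $H(-p,q)=H(p,q)$.
\end{enumerate}
There one looks for brake solutions, which satisfy $p(0)=p(T/2)=0$. Liu \cite{Liu10} obtained minimal period $T$ or $T/2$ in the strictly convex case. Zhang \cite{Zh11} obtained the lower bound $T/(2n+2)$ in the convex case; see \cite{Zhou25} for the later bound $T/(n+1)$. Zhou \cite{Zhou25} obtained minimal period $T$ when $H_{qq}(x)>0$ for $x\ne0$ and $H_{pp}\ge0$ along the solution. For second order systems with even potentials the conjecture was recently proved by Duan and Wu \cite{DW26}.

These results leave open whether convexity alone implies the conjecture. We answer this question in every dimension.

\subsection{Main results}

\begin{theorem}\label{t:positive}
Let $H\in C^2(\R^{2n},\R)$ be convex and satisfy {\rm(H1)--(H3)}. For every $T>0$, the system \eqref{e:HS} has a non-constant solution of minimal period $T/k$, where $k$ is an integer with
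\[1\le k\le\max\{1,n-1\}.\]
\end{theorem}

\begin{theorem}\label{t:negative}
Let $n\ge3$ and $T>0$. There is a convex $H\in C^\infty(\R^{2n},\R)$ satisfying {\rm(H1)--(H4)} such that \eqref{e:HS} has no solution of minimal period $T$. Moreover $H(x)>0$ for $x\neq0$, and $H''$ is positive definite outside a compact subset of a linear subspace of codimension two.
\end{theorem}

\begin{corollary}
The Rabinowitz conjecture holds for all convex $C^2$ Hamiltonians on $\R^{2n}$ if and only if $n\le2$. For $n=3$, one of $T$ and $T/2$ is always a minimal period, but $T$ need not be.
\end{corollary}

Theorem \ref{t:negative} excludes all periodic solutions of minimal period $T$, and in particular all brake solutions. So the strictness cannot be dropped from the theorem of Ekeland and Hofer, and $H_{qq}>0$ cannot be weakened to $H_{qq}\ge0$ in the theorem of Zhou.

If (H3) holds globally, there is also a bound independent of $n$.

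\begin{theorem}\label{t:global}
In Theorem \ref{t:positive}, assume that $\mu H(x)\le x\cdot H'(x)$ for all $x$. Then we can also require
\[k\le\frac{(\mu-1)^2}{\mu(\mu-2)}.\]
In particular, if $\mu>1+\sqrt2$, then every $T>0$ is a minimal period.
\end{theorem}

We do not decide the conjecture for non-convex Hamiltonians on $\R^4$. We also do not know whether the bound $n-1$ is optimal for $n\ge4$.

\subsection{Methods and new observations}

One count underlies Theorems \ref{t:positive} and \ref{t:negative}. A $k$-fold iterate gives $2(k-1)$ negative directions of the dual action functional. Half of them come from the broken Jacobi fields used by Ekeland and Hofer. A direction in which $H''$ vanishes along the whole solution can destroy at most one negative direction. Moreover, the flat directions of an iterated mountain-pass solution have codimension at least four. This gives Theorem \ref{t:positive}. It also suggests looking in $\R^6$ for a double iterate with exactly two flat directions.

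The example is built in three steps. First we write down a non-convex model whose $T$-periodic solutions are given by the critical points of explicit functions. Next we push the mountain-pass point along its level set until it merges with a double iterate. This step is in the spirit of the merging of critical points by Takens \cite{Ta68}. Finally we make the model convex by a symplectic change of variables. That change is generated by a rational function of two complex variables, and its holomorphy lets the estimate close with only one extra degree of freedom.

Theorem \ref{t:global} uses the rescaling of an iterated loop that goes back to Clarke and Ekeland \cite{CE80}.

Section \ref{s:mp} studies the mountain-pass solution. Section \ref{s:tools} contains the tools for removing periodic solutions. Section \ref{s:example} constructs the example in $\R^6$. The main theorems are proved in Section \ref{s:proofs}, and the pushing lemma in the Appendix.

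\section{Study of the mountain-pass solution}\label{s:mp}

\subsection{Approximation by strictly convex Hamiltonians}

For a $T$-periodic $u$ of mean zero, let $\Pi u$ be its primitive of mean zero. For a convex function $G$ with Fenchel conjugate $G^*$, put
\[\psi_G(u)=\int_0^T\Big[\tfrac12\langle Ju,\Pi u\rangle+G^*(-Ju)\Big]dt\]
on the functions of mean zero in $L^{\mu/(\mu-1)}$. If $x$ is a $T$-periodic solution for $G$, then
\begin{equation}\label{e:action}
\psi_G(\dot x)=\int_0^T\Big[\tfrac12x\cdot G'(x)-G(x)\Big]dt.
\end{equation}
If $\psi_G(e)<0$, let $d_G(e)$ be the infimum of $\max\psi_G$ over all paths from $0$ to $e$. We use the theorem of Ekeland and Hofer in the following form.

\begin{theorem}[\cite{EH85}; see also {\cite[Chapter IV]{Ek90}}]\label{t:EH}
Let $G\in C^2$ satisfy {\rm(H1)--(H3)}. Assume that $G''(x)>0$ for $x\ne0$ and that $G(x)=O(|x|^\mu)$ at infinity. If $\psi_G(e)<0$, there is a solution $x$ of minimal period $T$ with $\psi_G(\dot x)=d_G(e)$, for which the form
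\begin{equation}\label{e:form}
u\mapsto\int_0^T\big[\langle Ju,\Pi u\rangle+\langle G''(x)^{-1}Ju,Ju\rangle\big]dt
\end{equation}
on the $L^2$ functions of mean zero has Morse index at most one.
\end{theorem}

In the rest of this section $H$ is as in Theorem \ref{t:positive}. For $K>\bar r$ we use the truncation of \cite{Ra78}, made convex as in \cite{Zhou25}:
\[\tilde H=\chi(|x|)H+(1-\chi(|x|))M_1|x|^\mu+M_2(|x|-K)_+^\mu.\]
Here $\chi$ decreases from $1$ to $0$ on $[K+1,K+2]$, and $M_1|x|^\mu\ge H$ on that shell. For large $M_2$, the function $\tilde H$ is convex and satisfies (H1)--(H3) with the same $\mu$ and $\bar r$. Put
\[G_j=\tilde H+|x|^\mu/j,\qquad c_j=\inf_e d_{G_j}(e).\]
Let $x_j$ be given by Theorem \ref{t:EH}, with $e$ chosen so that $\psi_{G_j}(\dot x_j)\le c_j+1/j$.

\begin{lemma}\label{l:limit}
If $K$ is large, a subsequence of $x_j$ converges in $C^1$ to a non-constant solution $x$ of \eqref{e:HS} with $|x|<K$.
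\end{lemma}

\begin{proof}
By (H3), $G_j\ge a|x|^\mu-b$ with $a>0$ and $b$ independent of $j$ and $K$. Hence $G_j^*(y)\le a'|y|^{\mu/(\mu-1)}+b$. Testing with the multiples of a fixed circular loop gives $c_j\le C$.

By \eqref{e:action} and (H3), $\psi_{G_j}(\dot x_j)\ge(\mu/2-1)TG_j(x_j)-C$. So $|x_j|$ has a bound independent of $j$ and $K$. Choose $K$ larger than this bound and apply Ascoli's theorem.

Suppose that the limit is a constant $x_0$. Then $H(x_0)=0$. For $0\le t<1$, convexity gives
\[H(tx_0+v)\le(1-t)H\big(v/(1-t)\big)=o(|v|^2).\]
So $H''(tx_0)=0$, and by continuity $H''(x_0)=0$. Therefore $G_j''(x_j)\to0$ uniformly. Since $\ddot x_j=JG_j''(x_j)\dot x_j$, Wirtinger's inequality gives $\dot x_j=0$ for large $j$, which is false.
\end{proof}

\subsection{Morse index and flat directions of an iterated solution}

Let $T/k$ be the minimal period of $x$. Put
\[A(t)=H''(x(t)),\qquad A_j(t)=G_j''(x_j(t)),\qquad \Y=\bigcap_t\ker A(t).\]
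Then $A_j\to A$ uniformly. Each $y\in\Y$ is a constant solution of $\dot v=JAv$.

\begin{lemma}\label{l:upper}
If $k\ge2$, then $\dim\Y\le2n-4$.
\end{lemma}

\begin{proof}
The difference $x_j(t+T/k)-x_j(t)$ is not zero. It solves a linear system whose matrix tends to $JA$. After normalization, a subsequence converges to a solution $v\neq0$ of $\dot v=JAv$ with $\sum_{l=0}^{k-1}v(t+lT/k)=0$. So the monodromy matrix $M$ over the time $T/k$ has an eigenvalue other than $1$.

Let $V$ be the real invariant subspace of $M$ belonging to all such eigenvalues, and let $V(t)$ be its image under the linearized flow. The space $V$ is symplectic, has dimension at least $2$, and is orthogonal to $\ker(M-\Id)$ for the form $\omega=\langle J\cdot,\cdot\rangle$. Hence $V(t)$ is $\omega$-orthogonal to $\Y$ and to $\dot x(t)$.

For $y\in\Y$, the function $\omega(y,\dot x(t))$ is constant and has mean zero. So the $\omega$-orthogonal $\Y^\omega$ contains $V(t)\oplus\R\dot x(t)$ for every $t$. If $\dim\Y^\omega=3$, then $\dot x(t)$ spans the kernel of $\omega$ on $\Y^\omega$, which is a fixed line. This is impossible, since $\dot x$ has mean zero and never vanishes. Thus $\dim\Y^\omega\ge4$.
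\end{proof}

\begin{lemma}\label{l: lower}
We have $\dim\Y\ge2k-3$.
\end{lemma}

\begin{proof}
On the space of $\zeta\in L^2$ with $\int_0^TA\zeta\,dt=0$, consider the symmetric form
\[\mathfrak q(\zeta,\zeta')=\int_0^T\langle A\zeta',\zeta-\Pi(JA\zeta)\rangle\,dt.\]
Divide $[0,T]$ into $k$ equal intervals $\Delta_l$, and put $v_0=\dot x(0)$. Let $\varphi$ be a function of mean zero that is constant on each $\Delta_l$. Let $\phi$ be a periodic primitive of another such function, with slope $a_l$ on $\Delta_l$. Define
\[\zeta_0=\varphi\dot x,\qquad\zeta_1=\phi\dot x,\qquad\zeta_2=\varphi v_0.\]
Since $JA\dot x=\ddot x$, and $x$ and $A$ have period $T/k$, all three satisfy the constraint. Up to additive constants,
\[\zeta_0-\Pi(JA\zeta_0)=\varphi v_0,\qquad
\zeta_1-\Pi(JA\zeta_1)=a_l\,(x-x(0))\ \text{ on }\Delta_l.\]
Integration by parts on each $\Delta_l$ gives $\mathfrak q(\zeta_0,\zeta_0)=\mathfrak q(\zeta_0,\zeta_1)=0$ and
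\[\mathfrak q(\zeta_1,\zeta_1)=-\sum_la_l^2\int_{\Delta_l}x\cdot H'(x)\,dt,\qquad
\mathfrak q(\zeta_0,\zeta_2)=\int_0^T\varphi^2\langle Av_0,v_0\rangle\,dt.\]
Here $x\cdot H'(x)\ge H(x)>0$. Also $v_0\notin\Y$, because otherwise $\dot x\equiv v_0$. So, for small $\eta>0$, the form $\mathfrak q$ is negative definite on the space $W$ of the functions $\zeta_1+\zeta_0-\eta\zeta_2$. This space has dimension $2(k-1)$.

The matrix $\int_0^TA\,dt$ is positive definite on $\Y^\perp$. So for $\zeta\in W$ there is a constant $b_j(\zeta)\in\Y^\perp$ with
\[\int_0^TA_j(\zeta+b_j(\zeta))\,dt\in\Y.\]
The linear maps $b_j$ tend to zero. The integral vanishes on a subspace of $W$ of codimension at most $\dim\Y$. On this subspace, evaluate \eqref{e:form} for $x_j$ at $u=JA_j(\zeta+b_j(\zeta))$. The result is $\mathfrak q(\zeta,\zeta)+o(1)\|\zeta\|^2$. Theorem \ref{t:EH} now gives $2(k-1)-\dim\Y\le1$.
\end{proof}

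\section{Removing solutions of a given minimal period}\label{s:tools}

From now on we identify $\R^{2n}$ with $\C^n$, so that \eqref{e:HS} reads $\dot z=i\nabla H(z)$. We put $I_j=|z_j|^2/2$ and $Q_\omega=\sum\omega_jI_j$. A solution is called \emph{primitive} if its minimal period is $2\pi$. All Hamiltonians below are invariant under complex conjugation, and all cut-off functions are chosen accordingly. We write $\rho(\tau)=e^{-1/\tau}$.

\subsection{Periodic solutions as critical points}

The first lemma is a form of Yorke's period bound \cite{Yo69}.

\begin{lemma}\label{l:yorke}
Let $\omega\in\Z^n$. Let $g$ be invariant under the flow of $Q_\omega$, with $\|g''\|<1$, on an invariant open set. Then every $2\pi$-periodic solution for $Q_\omega+g$ in this set is a flow line of $Q_\omega$ consisting of critical points of $g$.
\end{lemma}

\begin{proof}
Undoing the flow of $Q_\omega$ gives a $2\pi$-periodic solution $y$ for $g$. Its velocity has mean zero and satisfies $\ddot y=ig''(y)\dot y$. By Wirtinger's inequality, $\dot y=0$.
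\end{proof}

For the flow of $I_1+kI_2$ on $\{z_1\ne0\}\subset\C^2$, the quantities
\begin{equation}\label{e:w}
\tau=I_1>0,\qquad w=z_2(\bar z_1/|z_1|)^k\in\C
\end{equation}
are coordinates on the orbit space. The orbits with $z_1=0$ have minimal period $2\pi/k$, so they are not primitive if $k\ge2$. The next lemma pushes a critical point onto these orbits. It is proved in the Appendix.

\begin{lemma}\label{l:push}
Let $\iota$ be a linear involution of $\R^d$, and let $f$ be a smooth $\iota$-invariant function on $\{\tau>0\}\times\R^d$. Assume the following.
\begin{enumerate}
\item[\rm(i)] In coordinates $(\alpha,\beta,\xi)$ centred at a point $p$, we have $f=c-\alpha\beta+q(\xi)$. Here $\alpha,\beta$ are invariant, $q$ is a nondegenerate diagonal quadratic form, and $\iota$ acts diagonally on $\xi$.
\item[\rm(ii)] A smooth embedded arc $\Gamma\subset\{f=c\}$, fixed pointwise by $\iota$, leaves $p$ along $\{\alpha\ge0,\ \beta=0,\ \xi=0\}$. It contains no other critical point, and it ends transversally at a point $p_0$ of $\{\tau=0\}$.
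\item[\rm(iii)] Near $p_0$ we have $f=c+\rho(\tau)u$, where $u$ is smooth up to $\tau=0$ and $d(u|_{\tau=0})\ne0$ at $p_0$.
\end{enumerate}
Then there is an invariant function $\gamma$, supported in any prescribed neighbourhood of $\bar\Gamma$, with two properties. First, $\gamma/\rho(\tau)$ is smooth up to $\tau=0$. Second, every critical point of $f+\gamma$ is a critical point of $f$ other than $p$.
\end{lemma}

In the coordinates \eqref{e:w}, such a $\gamma$ extends smoothly across $z_1=0$ and vanishes there to infinite order.

\subsection{Raising the frequencies}

\begin{lemma}\label{l:Rk}
For each $k\ge2$ there is a smooth function $R_k$ on $\C^2$, invariant under the flow of $I_1+kI_2$, with no critical point in $\{z_1\ne0\}$. It equals $I_1+2I_2$ near $0$, and $-2I_1-I_2$ plus a constant outside a compact set.
\end{lemma}

\begin{proof}
Choose a concave function $\Theta$ with $\Theta(r)=r$ near $0$, $\Theta(r)=c-(r-1)^2$ near $1$, and $\Theta'=-2$ for large $r$. Put $r=I_1+I_2$ and $f=\Theta(r)+I_2$.

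At fixed $r$ we have $\partial f/\partial I_2=1$. So the only critical point with $\tau>0$ is $(\tau,w)=(1,0)$. Near it, (i) holds with $\xi=\im w$ and $\alpha,\beta=1-r\pm\re w/\sqrt2$. Let $\Gamma$ be the arc $I_2=c-\Theta(r)$, $w\ge0$, $r\le1$. Along it $d\tau/dr=1+\Theta'>0$, so it reaches $\tau=0$ transversally.

Near the circle in which this arc ends, $(\tau,f,\arg w)$ are coordinates. There we replace $f-c$ by
\[(f-c)\big[1-\chi(f-c)\chi(\tau)(1-\rho(\tau))\big].\]
Here $\chi$ is an even cut-off function of small support, equal to $1$ near $0$ and nonincreasing on $[0,\infty)$. For $\tau>0$ the derivative of this expression in $f$ is positive. So no critical point is created, the level $c$ is unchanged, and (iii) holds. Now apply Lemma \ref{l:push}, with $\iota$ the conjugation.
\end{proof}

Let all $\omega_j$ be positive and not integers. Denote by $\mathcal C(\omega)$ the class of smooth convex functions $E$ on $\C^n$ such that:
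\begin{itemize}
\item $E$ has no primitive solution;
\item $E''>0$ wherever $z_1\ne0$;
\item $\nabla(E-Q_\omega)$ is bounded.
\end{itemize}

\begin{proposition}\label{p:raise}
Let $E\in\mathcal C(\omega)$ with $\omega_2>2$. Then there is $\tilde E\in\mathcal C(\tilde\omega)$ that equals $E$ near $0$ and equals $Q_{\tilde\omega}$ plus a constant outside a compact set. The $\tilde\omega_j$ are greater than $1$ and rationally independent.
\end{proposition}

\begin{proof}
Suppose that $\omega_l<1$ and $k-1<\omega_2<k$. For small $\e>0$ and large $L$, put
\[M=I_l+kI_2-\e^2L^2R_k(z_l/L,z_2/L)+\sum_{j\ne2,l}\omega'_jI_j,\]
where $\omega_j'$ is slightly larger than $\omega_j$. Then $M''>0$, and $M$ has no primitive solution by Lemmas \ref{l:yorke} and \ref{l:Rk}. At infinity, its $l$-th and second frequencies are $1+2\e^2$ and $k+\e^2$.

On a ball of radius comparable to $L$, $M$ equals a form $Q_{\omega'}$. Each $\omega_j'$ exceeds $\omega_j$ and has the same integer part. Also $M-E$ is comparable to $|z|^2$ for large $|z|$, uniformly in $L$.

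Let $\theta$ be a smooth even convex function with $\theta(t)=|t|$ for $|t|\ge1$. For large $C$, define the regularized maximum
\[E_1=\tfrac12\big[E+M-C+\theta(E-M+C)\big].\]
It is convex, and it equals $E$ near $0$ and $M-C$ outside a compact set. Its gradient is a convex combination of $\nabla E$ and $\nabla M$.

A solution for $E_1$ that avoids the set $\{|E-M+C|\le1\}$ is a solution for $E$ or for $M$, so it is not primitive. A solution that meets this set stays where $|z|$ is comparable to $\sqrt C$, by conservation of energy. Take $L\gg\sqrt C$. Then
\[\dot z_j=i\omega_j(t)z_j+O(1),\qquad\omega_j\le\omega_j(t)\le\omega'_j.\]
The mean of $\omega_j(t)$ is bounded away from $\Z$. So the $2\pi$-periodic solutions of this system have a bound independent of $C$. For large $C$ this is a contradiction.

Thus $E_1$ lies in one of the classes $\mathcal C$, with one frequency fewer below $1$. Repeat until no such frequency is left. Then glue once more in the same way, taking for $M$ a form $Q_{\tilde\omega}$ with slightly larger, rationally independent frequencies.
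\end{proof}

\section{A convex Hamiltonian on $\C^3$ without primitive solutions}\label{s:example}

We write the points of $\C^3$ as $(x,Y)$ with $x=(z_1,z_2)$, and put
\[\tau=I_1,\qquad r=I_1+I_2,\qquad Q=I_1+2I_2.\]
A function is called \emph{toric} if it depends on $x$ only through $I_1$ and $I_2$. The \emph{axis} is the set $\{z_2=0\}$.

Constants are chosen in the order in which they appear, and $\e$ is chosen last. The constants $s_0$, $\delta$ and $1/\Lambda$ are small. The condition on $s_0$ is absolute, and the conditions on $\delta$ and $\Lambda$ depend only on $s_0$.

\subsection{The unperturbed system and a positive form}

Choose a nondecreasing function $s(r)$ with $s=s_0$ for $r\le8$ and $s=1$ for $r\ge r_1$. Let $|rs'|+|r^2s''|$ be so small that
\[H_0(x)=r+s(r)I_2\]
satisfies $H_0''\ge\frac9{10}\Id$. Thus $H_0=Q$ for $r\ge r_1$. Put $r_2=r_1+1$ and $\tau_*=r_2+1$.

Let $S(x,Y)$ be real linear in $Y$. Put $\xi=i\nabla_xS$ and $G=\langle\nabla H_0,\xi\rangle$. Let $\dot\xi$ be the derivative of $\xi$ along the flow of $H_0$. Differentiation gives $\nabla_xG=H_0''\xi+i\dot\xi$. At each $x$ we obtain a quadratic form in $Y$:
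\begin{equation}\label{e:D}
\begin{split}
D_S&=\langle\nabla_xG,\xi\rangle-\langle(H_0'')^{-1}\nabla_xG,\nabla_xG\rangle\\
&=-\langle i\dot\xi,\xi\rangle-\langle(H_0'')^{-1}i\dot\xi,i\dot\xi\rangle.
\end{split}
\end{equation}
We shall use
\[f_0=\frac{z_1^{29}}{(z_1^2+z_2)^{14}},\qquad S_0=\im(Y\bar f_0).\]

\begin{lemma}\label{l:D}
Where $r>r_1$ and $z_1^2+z_2\ne0$, we have $D_{S_0}=\frac12|\partial f_0/\partial z_2|^2|Y|^2$. On the axis, for $\tau>0$, we have $D_{S_0}=\frac{s}{1+s}|14Y/z_1|^2$.
\end{lemma}

\begin{proof}
Since $f_0$ is holomorphic, $\xi_j=Y\,\overline{\partial f_0/\partial z_j}$. Moreover
\[f_0(e^{it}z_1,e^{2it}z_2)=e^{it}f_0(z_1,z_2).\]
So in both cases $\dot\xi_1=0$ and $\dot\xi_2=i\xi_2$. In both cases $H_0''=\operatorname{diag}(1,1+s)$. Thus \eqref{e:D} gives $D_{S_0}=\frac s{1+s}|\xi_2|^2$.
\end{proof}

By continuity there is $\delta_1\in(0,1)$ such that $D_{S_0}$ is positive definite on $\{\tau\ge5,\ I_2\le\delta_1\}$. Let $\chi(I_2)$ be a cut-off function, equal to $1$ near $0$ and to $0$ for $I_2\ge\delta_1$. Let $\nu(\tau)$ increase from $0$ to $1$ on $[5,6]$.

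\subsection{The reduced function}

Let $0<\delta\le1/10$. Choose a concave function $h$ with $h'(t)=\delta(1-t)$ for $t\le4$, with $h(t)=-t$ for $t\ge6$, and with $|h''|\le2$.

Fix a function $m$ with $m(t)=t$ on $[0,2]$, $0\le m\le3$, $|m'|\le1$, and $m=0$ for $t\ge6$. Put
\[\lambda=\sqrt{\tau/(2\tau_*)},\qquad\sigma=\delta/(4\tau_*),\]
so that $\sigma\tau=\delta\lambda^2/2$. For $\lambda\le4$ and $\ell\in\C$, define
\[b(\tau,\ell)=h(|\ell|^2)+|\ell|^2+\delta\lambda\,m(|\ell|)\frac{\re\ell}{|\ell|}.\]
At $\lambda=4$ we have $|\partial_\tau b|\le3\sigma/4$. So we can extend $b$ to all $\tau$, with support in $|\ell|\le6$, so that $|\partial_\tau b|<\sigma$ for $\lambda\ge4$ and $b=0$ for large $\tau$. For $\tau\le\tau_*$, and with an absolute constant $C$,
\begin{equation}\label{e:b}
\|b(\tau,\cdot)\|_{C^2}\le C,\qquad\partial_\ell^2b\le(2+C\delta)\Id.
\end{equation}
Put
\[P(\tau,\ell)=\sigma\tau-|\ell|^2+b(\tau,\ell),\qquad c=h(0)+\delta/8.\]

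\begin{lemma}\label{l:P}
The only critical point of $P$ with $\tau>0$ is $(\tau_*,-1/\sqrt2)$.
\end{lemma}

\begin{proof}
For $\lambda\ge4$ we have $\partial_\tau P>0$. For $\lambda\le4$ and $|\ell|\ge2$, the radial derivative of $P$ is at most $-12\delta+4\delta<0$. For $\lambda\le4$ and $|\ell|\le2$,
\begin{equation}\label{e:P}
P=c+\frac\delta2\Big[(\lambda+\re\ell)^2+(\im\ell)^2-(|\ell|^2-\tfrac12)^2\Big].
\end{equation}
This gives the assertion.
\end{proof}

Fix a constant $A>\sigma+\sup|\chi'|\sup|b|+\sup_{\tau\ge5}|\partial_\tau b|$. Let $I_*=r_2+5$ and
\[Z=\{z_1=0,\ |I_2-I_*|\le1\}\subset\C^2.\]
Let $d(I_2)\ge0$ be a smooth function that vanishes exactly for $|I_2-I_*|\le1$. Choose smooth toric functions $R_0(x)$ and $\kappa(x)$ with the following properties.
\begin{enumerate}
\item[(a)] For $I_2\le r_2+1$, we have $R_0=\sigma I_1+AI_2$ and $\kappa=1$.
\item[(b)] Near $Z$, we have $R_0=c+\rho(\tau)$ and $\kappa=d^{20}+\rho(\tau)$.
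\item[(c)] $\partial R_0/\partial I_1>0$ for $I_1>0$, and $\kappa>0$ off $Z$.
\item[(d)] Outside a compact set, $\kappa=1$ and $R_0=\sigma I_1+a(I_2)$, where $a'=-1$ for large $I_2$.
\end{enumerate}
For $R_0$ one can take $a(I_2)$ plus a convex combination, with weights depending on $I_2$, of $\sigma I_1$ and a suitable increasing function of $I_1$.

Define
\[R^0(x,Y)=R_0-\kappa|Y|^2+\nu(\tau)\chi(I_2)b(\tau,Y).\]
By the choice of $A$,
\begin{equation}\label{e:mono}
(\partial_{I_2}-\partial_{I_1})R^0>0\ \text{ for }7\le r\le r_2,\qquad
\partial_{I_2}R^0>0\ \text{ for }I_2\le\delta_1.
\end{equation}

We use the coordinates \eqref{e:w} with $k=2$, in the region $r>r_2$. A critical point of $R^0$ with $I_2>\delta_1$ would have $Y=0$, contrary to (c). One with $I_2\le\delta_1$ has $w=0$ by \eqref{e:mono}, and there $R^0=P(\tau,Y)$. So the only critical point is
\[p:\quad(\tau,w,Y)=(\tau_*,0,-1/\sqrt2).\]

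\begin{lemma}\label{l:gamma}
The point $p$ satisfies the hypotheses of Lemma \ref{l:push}, with $\iota$ the conjugation. The arc $\Gamma$ can be chosen in $\{r>r_2,\ w\ge0\}$, and it ends over a point with $I_2=I_*$.
\end{lemma}

\begin{proof}
By \eqref{e:P}, condition (i) holds with $\xi=(\im Y,\re w,\im w)$ and
\[\alpha=(|Y|^2-\tfrac12)+(\lambda+\re Y),\qquad
\beta=\tfrac\delta2\big[(|Y|^2-\tfrac12)-(\lambda+\re Y)\big].\]
We build $\Gamma$ with $Y$ real and negative.
\begin{enumerate}
\item With $w=0$, follow the curve $\lambda=Y^2-Y-\frac12$ as $Y$ decreases, until $\lambda=4$. This happens at a value $Y_1\in(-2,-1)$.
\item For $Y<Y_1$ we have $P<c$ at $\lambda=4$. For $\lambda\ge4$ the function $P$ increases to infinity with $\tau$. So the level curve continues as a graph $\tau(Y)$, and $\tau(Y)\to\infty$ as $Y\to-\infty$. Follow it until $b$ vanishes and $R_0>c$ for all $I_2\le I_*$.
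\item From now on put $Y=-\sqrt{(R_0-c)/\kappa}$. Increase $w$ to $\sqrt{2I_*}$, and then decrease $\tau$ to $0$. By (b) and (c), $R_0>c$ on the way.
\end{enumerate}
Round the corners inside the regular level surface. Near the end point, $Y=-1$ on $\Gamma$ and $R^0=c+\rho(\tau)(1-|Y|^2)$. This gives (iii).
\end{proof}

Let $\gamma$ be given by Lemma \ref{l:push}. Then
\begin{equation}\label{e:nocrit}
R^0+\gamma\ \text{ has no critical point with }z_1\ne0\text{ and }r>r_2.
\end{equation}
Put $b^\sharp=\nu\chi b+\gamma$. Let $\Sh\subset\C^2$ be the projection of the compact set $\supp b^\sharp$.

Note that $|z_1^2+z_2|=|2\tau+w|$. So, if $\supp\gamma$ is thin enough, then $r>r_2$ on $\supp\gamma$, $z_1^2+z_2\ne0$ on $\Sh$, and $\Sh\cap\{z_1=0\}\subset Z$. By Lemma \ref{l:D} and the choice of $\delta_1$, we then have $D_{S_0}\ge c_0|z_1|^{58}|Y|^2$ on $\Sh$, with $c_0>0$.

\subsection{The model Hamiltonian}

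The function $b^\sharp$ vanishes to infinite order on $\{z_1=0\}$. So we can choose $B\ge1$ with
\begin{equation}\label{e:B}
B^2D_{S_0}\ge2\,\partial_Y^2b^\sharp\quad\text{over }\Sh.
\end{equation}
Let $\tilde B(r)$ increase from $1$ to $B$ on $[4,5]$. Put
\[f=Bz_1+\tilde B(r)(f_0-z_1),\qquad S=\chi_1(x)\im(Y\bar f).\]
Here $\chi_1$ has compact support in $\{r>1,\ z_1^2+z_2\neq0\}$. It equals $1$ near $\Sh$, near $Z$, and near the part $2\le\tau\le6$ of the axis.

On $\Sh$ and near $Z$, we have $D_S=B^2D_{S_0}$. On the axis $f_0=z_1$. So on its part $2\le\tau\le6$,
\begin{equation}\label{e:xi}
\xi_1=BY,\qquad\xi_2=-14\tilde B(r)Y/\bar z_1,
\end{equation}
and $D_S$ is positive definite there. Hence $D_S\ge0$ near the compact set
\[\Sh'=\Sh\cup Z\cup\{z_2=0,\ 3\le\tau\le6\}.\]

We can therefore choose a smooth function $\kappa_1(x)\ge0$ that vanishes near $\Sh'$ and satisfies
\begin{equation}\label{e:kappa1}
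D_S+2\kappa_1|Y|^2\ge0\quad\text{everywhere}.
\end{equation}
Like $\Sh'$, it can be taken invariant under the flow of $Q$, and toric on a neighbourhood of $\{r\le r_2\}$. We take it constant outside a compact set. We also take it large on the part $\tau\le2$ of the axis, as required in Case 3 of Proposition \ref{p:convex}. Put
\[R=R^0+\gamma-\kappa_1|Y|^2.\]

Next we define a term supported in an $O(\e)$-neighbourhood of the axis. Let $\theta(\tau)$ increase from $0$ to $\pi/2$ on $[3,4]$. Put
\[u=\frac1\e\sqrt{\frac{s_0-\e^2A}2}\;\frac{z_2\bar z_1}{|z_1|},\qquad
\ell=u\cos\theta+Y\sin\theta,\qquad\ell'=Y\cos\theta-u\sin\theta,\]
and
\[\B=(1-\nu(\tau))\,\chi_0(|u|/\Lambda)\,b(\tau,\ell).\]
Here $\Lambda\ge6$, and $\chi_0$ is a fixed cut-off function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

For $\tau\le3$ we have $\B=b(\tau,u)$. This is smooth at $z_1=0$, because $\lambda\re u$ is a constant multiple of $\re(z_2\bar z_1)$. By \eqref{e:b}, for bounded $Y$ the Hessian of $\e^2\B$ has norm at most $Cs_0+O(\e)$, with $C$ absolute.

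There is a constant $Y_0$, independent of $\e$, such that
\begin{equation}\label{e:Y0}
|\nabla_Y(b^\sharp+\B)|\le Y_0\kappa.
\end{equation}
Near $Z$ this holds because $\gamma/\rho(\tau)$ is smooth. Choose a radial convex function $\Phi(Y)$ with $\|\Phi''\|\le1/4$ such that:
\begin{itemize}
\item $\Phi=0$ for $|Y|\le Y_0$;
\item $\Phi''$ is uniformly positive definite for $|Y|\ge Y_0+1$;
\item $\Phi=|Y|^2/20$ plus a constant for large $|Y|$.
\end{itemize}
Let $\vartheta(Y)$ be a radial cut-off function of compact support, equal to $1$ for $|Y|\le Y_0+2$. The model Hamiltonian is
\begin{equation}\label{e:K}
K=H_0-\e^2R_0+\Phi(Y)-\e^2\vartheta(Y)\,(R-R_0+\B).
\end{equation}

\begin{proposition}\label{p:noprimitive}
For small $\e$, the Hamiltonian $K$ has no primitive solution.
\end{proposition}

\begin{proof}
We begin with the points where $\nabla_YK=0$. They satisfy $|Y|\le Y_0+1$, because beyond this radius $|\nabla\Phi|$ has a positive lower bound.

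Suppose also that $z_1\ne0$. Then $\kappa>0$, and pairing $\nabla_YK$ with $Y$ gives $|Y|<Y_0$ by \eqref{e:Y0}. So $\Phi=0$ and $\vartheta=1$ near the point. Where $\kappa_1>0$, the function $b^\sharp+\B$ does not depend on $Y$, and hence $Y=0$. So the gradient of $\kappa_1|Y|^2$ vanishes at the point. We may therefore ignore $\Phi$, $\vartheta$ and $\kappa_1$ at such points.

Near $\{r\le r_2\}$, the function $K$ is invariant under the flow of $r$. So along a solution either $r$ is constant and at most $r_2$, or $r>r_2$ at all times. Consider a $2\pi$-periodic solution.

\medskip
\textbf{Case 1:} $r\le7$. Since $s_0$ is small, Lemma \ref{l:yorke} applies to $K=r+(K-r)$. So the solution consists of critical points of $K-r$.

If $z_1\ne0$, these give critical points, in the variables $(\tau,u,Y)$, of
\[\sigma\tau-|u|^2-|Y|^2+\B+\nu\chi b.\]
By \eqref{e:b}, the equation for $u$ bounds $|u|$ by an absolute constant, which we take smaller than $\Lambda$. So $\chi_0=\chi=1$ near the point. Since $\ell=Y$ wherever $\nu\neq0$, the function equals $P(\tau,\ell)-|\ell'|^2$ there. By Lemma \ref{l:P} it has no critical point with $\tau\le7$.

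If $z_1=0$, then $Y=0$. The equation for $z_2$ gives $|u|=0$ or $|u|=1$. When $|u|=1$, the term containing $\re(z_2\bar z_1)$ makes $\nabla_{z_1}(K-r)$ nonzero. So the solution is the constant $0$.

\medskip
\textbf{Case 2:} $7<r\le r_2$. Here $K$ is toric, so $I_1$ and $I_2$ are conserved. Then $Y$ solves a planar system with Hessian of norm less than $1$. Hence $Y$ is constant and $\nabla_YK=0$. Each nonzero $z_j$ rotates with the frequency $\omega_j=\partial K/\partial I_j$, which must be an integer.

If $z_1z_2\ne0$, then
\[\omega_2-\omega_1=s-\e^2(\partial_{I_2}-\partial_{I_1})R^0\]
lies in $(0,1)$ by \eqref{e:mono}. This is impossible.

If $z_2=0$, then $\omega_1=1-\e^2\partial_\tau P$, so $\partial_\tau P=0$. We obtain a critical point of $P$ with $\tau<\tau_*$, contrary to Lemma \ref{l:P}.

If $z_1=0$, then $\omega_2\ge1+s_0-O(\e^2)>1$. So the solution is not primitive.

\medskip
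\textbf{Case 3:} $r>r_2$. Lemma \ref{l:yorke} applies to $K=Q+(K-Q)$. By \eqref{e:nocrit}, the solution has $z_1=0$. So it has period $\pi$.
\end{proof}

\subsection{Making the model convex}

Let $\Psi$ be the time-one map of the Hamiltonian $\e\vartheta S$ on $\C^3$. It is symplectic and has compact support. It commutes with conjugation, since $S$ changes sign under conjugation. Put
\[E=K\circ\Psi.\]

\begin{proposition}\label{p:convex}
For small $\e$, we have $E\in\mathcal C(1-\e^2\sigma,\ 2+\e^2,\ 1/10)$. Moreover $\nabla E(0)=0$ and $0<E''(0)<\Id$.
\end{proposition}

\begin{proof}
By Proposition \ref{p:noprimitive}, $E$ has no primitive solution. The behaviour at infinity follows from (d) and \eqref{e:K}.

Near the origin $\Psi=\Id$. The quadratic part of $K$ there is
\[r-\e^2\delta\big(\tfrac12\lambda^2+\lambda\re u+|u|^2\big)+\e^2(1+\kappa_1(0))|Y|^2.\]
The expression in parentheses is a positive definite quadratic form in $x$. This gives $\nabla E(0)=0$ and $E''(0)<\Id$.

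It remains to show that $E''>0$ whenever $x\notin Z$. Convexity then follows by continuity. Since $s_0$ is small, $E_{xx}\ge\frac12\Id$ everywhere. For $x$ outside a large compact set, $E$ is the sum of a function of $x$ and a function of $Y$, each with positive definite Hessian. For the other points we distinguish three cases.

\medskip
\textbf{Case 1:} $|Y|\ge Y_0+\frac32$. Here $E_{xY}=O(\e)$ and $E_{YY}=\Phi''+O(\e)$. So $E''>0$.

\medskip
In the remaining cases $\vartheta=1$ along the flow line from the point to its image. Let $\mathcal L$ denote differentiation along $i\nabla S$ on $\C^3$. Then $\mathcal LH_0=G$. Since $S$ is linear in $Y$, the functions $\mathcal LY$ and $\mathcal LG-\langle\nabla_xG,\xi\rangle$ depend on $x$ alone, and $\mathcal L^2Y$ is linear in $Y$.

\medskip
\textbf{Case 2:} $|Y|<Y_0+\frac32$ and $\Psi(x,Y)\notin\supp\B$. Put $\varrho=d(I_2)+|z_1|^3$ in a small fixed neighbourhood of $Z$, and $\varrho=1$ elsewhere. By (b) and the form of $f_0$:
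\begin{itemize}
\item $S$ and its derivatives up to order five are $O(\varrho^8)$;
\item $R-c$ and its derivatives up to order three are $O(\varrho^{14})$.
\end{itemize}
Near $Z$ the flow moves points by $O(\e\varrho^8)$, so these bounds hold along the flow line. Taylor's formula gives
\[(H_0-\e^2R)\circ\Psi=H_0+\e G+\e^2\big(\tfrac12\mathcal LG-R\big)+\e^3\mathcal E,\]
where the second derivatives of $\mathcal E$ are $O(\varrho^{22})$.

Let $\Psi^Y$ be the $Y$-component of $\Psi$. The Hessian of $\Phi\circ\Psi$ is the sum of a semi-positive form and $\nabla\Phi\cdot(\Psi^Y)''$. The $xx$, $xY$ and $YY$ blocks of the latter are $O(\e\varrho^8)$, $O(\e^2\varrho^{16})$ and $O(\e^3\varrho^{24})$. After discarding the semi-positive form, $E''$ has the blocks
\begin{align*}
xx:&\quad H_0''+O(\e\varrho^8),\\
xY:&\quad\e\nabla_xG+O(\e^2\varrho^{14}),\\
YY:&\quad\e^2\big(\langle\nabla_xG,\xi\rangle-R_{YY}\big)+O(\e^3\varrho^{22}).
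\end{align*}
Since $\nabla_xG=O(\varrho^8)$, formula \eqref{e:D} shows that the Schur complement of the first block is
\[\e^2\Big[D_S+2(\kappa+\kappa_1)\Id-\partial_Y^2b^\sharp+O(\e\varrho^{22})\Big].\]

By \eqref{e:B} and \eqref{e:kappa1}, the first three terms in the bracket add up to at least $2\kappa\Id$. Near $Z$ they add up to at least
\[\tfrac12D_S+2\kappa\Id\ge c_1\big(|z_1|^{58}+d^{20}\big)\Id,\qquad c_1>0.\]
So in all cases their sum is at least $c_2\varrho^{20}\Id$ with $c_2>0$. For small $\e$ this dominates the error term. Hence $E''>0$ when $x\notin Z$.

\medskip
\textbf{Case 3:} $|Y|<Y_0+\frac32$ and $\Psi(x,Y)\in\supp\B$. Then $z_2=O(\e)$ and $\tau\le6+O(\e)$. Write a tangent vector as $(v_1,v_2,y/\e)$.

For $\tau\le2$ we have $\B=b(\tau,u)$. As a form in $(v_1,v_2,y)$, the Hessian $E''$ is at least $\frac12\Id$ in $(v_1,v_2)$. Up to a semi-positive form and $O(\e)$, its other entries have bounds independent of $\kappa_1$, except for the term $2\kappa_1|y|^2$. So $E''>0$ if $\kappa_1$ was chosen large enough on this part of the axis.

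Let $\tau\ge2$. Up to $O(\e)$ we may evaluate $H_0''$, $\xi$ and $\dot\xi$ on the axis, and there \eqref{e:xi} holds with $y$ in place of $Y$. Put $v=(v_1,v_2)$. The contribution of $H_0\circ\Psi$ is
\begin{multline*}
\langle H_0''v,v\rangle+2\langle\nabla_xG,v\rangle+\langle\nabla_xG,\xi\rangle\\
=|v_1+\xi_1|^2+|v_2|^2+s_0|v_2+\xi_2|^2.
\end{multline*}
Put
\[v'=\sqrt{\frac{s_0}2}\,(v_2+\xi_2)\frac{\bar z_1}{|z_1|},\qquad
\eta=\sqrt{\frac{s_0}2}\,\frac{14\tilde B(r)}{|z_1|}.\]
Then $v'$ is the variation of $\e u\circ\Psi$. The last two terms above equal $\frac2{s_0}|v'+\eta y|^2+2|v'|^2$.

The terms $\e^2(\kappa+\kappa_1)|Y|^2$ contribute at least $2|y|^2$. The function $\B+\nu\chi b$ is $b(\tau,\ell)$ times a factor in $[0,1]$ whose $u$-derivatives are $O(1/\Lambda)$. So \eqref{e:b} gives, up to $O(\e)$,
\begin{equation}\label{e:tube}
\begin{split}
E''\ge{}&|v_1+\xi_1|^2+\frac2{s_0}|v'+\eta y|^2+2|y\cos\theta-v'\sin\theta|^2\\
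&-C(\delta+\Lambda^{-1})(|v'|^2+|y|^2).
\end{split}
\end{equation}

The linear forms $v'+\eta y$ and $y\cos\theta-v'\sin\theta$ are independent, because $\cos\theta+\eta\sin\theta>0$. For $\tau\le4$ we have $\tilde B=1$, so $\eta$ lies in a compact subinterval of $(0,\infty)$ depending only on $s_0$. For $\tau\ge4$ we have $\theta=\pi/2$, and $\eta$ has a positive lower bound depending only on $s_0$.

In both ranges, the second and third terms of \eqref{e:tube} add up to at least $c_3(|v'|^2+|y|^2)$. The constant $c_3>0$ depends only on $s_0$, and in particular not on $B$. Choosing $\delta$ and $1/\Lambda$ small in terms of $s_0$, we obtain $E''>0$.
\end{proof}

\section{Proof of the main theorems}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{t:positive}]
Let $x$ be the solution of Lemma \ref{l:limit}, with minimal period $T/k$. If $k\ge2$, Lemmas \ref{l:upper} and \ref{l: lower} give
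\[2k-3\le\dim\Y\le2n-4.\]
Since $k$ is an integer, $k\le n-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:global}]
Take the same $x$, and suppose that $k\ge2$. Put
\[\mathcal A=\frac12\int_0^Tx\cdot H'(x)\,dt,\qquad c=\mathcal A-TH(x).\]
By hypothesis, $\theta=c/\mathcal A$ lies in $[1-2/\mu,1)$. By \eqref{e:action} and the choice of $x_j$, we have $c\le\liminf c_j$.

For $0\le s\le1$, let $u_s(t)=s\,\dot x(t/k)$. We have $G_j^*\le\tilde H^*$, and $\tilde H^*$ is convex with $\tilde H^*(0)=0$. Also $\int_0^T\tilde H^*(-J\dot x)\,dt=\mathcal A+c$. Therefore
\[\psi_{G_j}(u_s)\le s(\mathcal A+c)-s^2k\mathcal A.\]
The right side is negative at $s=1$. Hence $c_j\le(\mathcal A+c)^2/(4k\mathcal A)$, and so
\[k\le\frac{(1+\theta)^2}{4\theta}\le\frac{(\mu-1)^2}{\mu(\mu-2)}.\]
The last expression is always greater than $1$. It is less than $2$ when $\mu>1+\sqrt2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:negative}]
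Multiplying $H$ by a constant, we may take $T=2\pi$. Add $\frac12\sum_{j>3}I_j$ to the function $E$ of Proposition \ref{p:convex}, and apply Proposition \ref{p:raise}. Subtract a constant, so that the resulting function $\tilde E$ has its unique minimum $\tilde E(0)=0$.

Choose $e_0>0$ so small that $\|\tilde E''\|<1$ on $\{\tilde E\le e_0\}$. Choose $e_1>e_0$ so large that $\tilde E=Q_{\tilde\omega}$ plus a constant on $\{\tilde E\ge e_1\}$. Let $F$ be a smooth convex function with $F(0)=F'(0)=0$ such that
\[0<F'<1\text{ on }(0,e_0),\qquad F'=1\text{ on }[e_0,e_1],\qquad F'(t)=2t\text{ for large }t.\]
Put $H=F\circ\tilde E$. This function is smooth, convex and positive away from $0$. It satisfies (H1)--(H3) with $\mu=3$. Its Hessian is positive definite outside a compact subset of $\{z_1=0\}$.

A primitive solution for $H$ on the level $\tilde E=e$ gives a solution for $\tilde E$ of minimal period $2\pi F'(e)$. We rule this out in three ranges.
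\begin{itemize}
\item If $e<e_0$, the period is less than $2\pi$. Wirtinger's inequality excludes this, as in Lemma \ref{l:yorke}.
\item If $e_0\le e\le e_1$, the solution is primitive for $\tilde E$. There are no such solutions.
\item If $e>e_1$, the period is at least $2\pi$. But by rational independence, the only minimal periods on this level are the numbers $2\pi/\tilde\omega_j<2\pi$.
\end{itemize}
So $H$ has no primitive solution.

Finally, $H(\bar z)=H(z)$. The symplectic rotation $z\mapsto iz$ turns this symmetry into (H4) and preserves all the other properties.
\end{proof}

\appendix
\section{Appendix: Proof of the pushing lemma}

\begin{proof}[Proof of Lemma \ref{l:push}]
\textbf{Step 1: a chart along $\Gamma$.} Near $p_0$, put $\alpha=2-\tau$. Choose $\xi$ there, vanishing on $\Gamma$, so that $(\tau,u,\xi)$ are coordinates and $\iota$ acts on $\xi$ as it does near $p$.

Along $\Gamma\setminus\{p\}$ the function $f$ is a submersion. The normal bundle of $\Gamma$ in $\{f=c\}$ splits into two eigenbundles of $\iota$. After changing the signs of some components of $\xi$ near $p_0$, the frames given at the two ends can be joined in each eigenbundle. By a partition of unity and averaging, we extend $\alpha$ and $\xi$ equivariantly so that $(\alpha,f,\xi)$ are coordinates near $\Gamma\setminus\{p\}$.

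Choose smooth functions $\lambda_1(\alpha)$ and $\lambda_2(\alpha)$, positive on $(0,2)$. They equal $\alpha$ and $1$ respectively near $\alpha=0$, and both equal $\rho(\tau)$ near $\alpha=2$. Define $\beta$ by
\[f=c-\lambda_1(\alpha)\beta+\lambda_2(\alpha)q(\xi).\]
This agrees with the given $\beta$ near $p$, and $\beta=q(\xi)-u$ near $p_0$. For small $a>0$ we obtain a chart on the box
\[-a<\alpha<2,\qquad|\beta|<a,\qquad|\xi|<a.\]

\textbf{Step 2: the perturbation.} Choose $A(\alpha)\ge0$ vanishing near $-a$, with $A'<0$ on $(-a/2,2)$. We also require that $B=A/\lambda_1$ be nonincreasing on $(0,2)$ and equal to a positive constant $B_0$ near $2$. These conditions are compatible: it suffices to let $B$ decrease fast enough where $\lambda_1'\ge0$.

Choose an odd function $\psi$ with support in $(-a,a)$, with $\beta\psi(\beta)\ge0$ and $B_0\psi'(0)>1$. Let it be concave on an interval $[0,\beta_1]$ and nonincreasing on $[\beta_1,a]$. We can make $\max|\psi|$ and $\max(-\psi')$ as small as we wish.

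Let $\chi$ be a cut-off function with support in $(-a,a)$, equal to $1$ near $0$. Put
\[\gamma=A(\alpha)\psi(\beta)\chi(|\xi|),\qquad F=f+\gamma.\]
Near $p_0$ we have $\gamma=B_0\rho(\tau)\psi\chi$, so $\gamma/\rho$ is smooth up to $\tau=0$.

\textbf{Step 3: $F$ has no critical point in the box.} The ratio $A/\lambda_2$ is bounded and $\psi$ is small. So $\partial_\xi F=0$ forces $\xi=0$. There
\[\partial_\beta F=-\lambda_1+A\psi',\qquad\partial_\alpha F=-\lambda_1'\beta+A'\psi.\]

If $\alpha\le-a/2$, then $\partial_\beta F>0$, because $\max(-\psi')$ is small.

If $-a/2<\alpha\le0$, then $\partial_\alpha F=0$ forces $\beta=0$, and again $\partial_\beta F>0$.

If $\alpha>0$, then $\partial_\beta F=0$ means $B\psi'(\beta)=1$. So $0<|\beta|<\beta_1$. By concavity, both $\psi(\beta)$ and $B\psi(\beta)-\beta$ are nonzero and have the sign of $\beta$. When $\lambda_1'\ge0$, the inequality $A'<0$ gives $\partial_\alpha F\ne0$. When $\lambda_1'<0$, we write
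\[\partial_\alpha F=\lambda_1'(B\psi-\beta)+\lambda_1B'\psi,\]
and this is again nonzero.

The box contains $p$, and $F=f$ outside it. This proves the lemma.
\end{proof}

\end{document}
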